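\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\begin{document}

\title{Polynomial Growth Bounds for Columnar Vortices in Inviscid Fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the three dimensional Euler equations linearized at a columnar
vortex whose vorticity and Richardson function are monotone. The Lamb-Oseen and
Kaufmann-Scully vortices are examples. Perturbations of finite energy were known
to grow more slowly than any exponential. We prove that they grow at most
polynomially. Under a mild nondegeneracy condition their $L^2$ norm is
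$O((t\log t)^{3/2})$, and the resolvent is $O(\sigma^{-5/2})$ at a small
distance $\sigma$ from the imaginary axis. For the Lamb-Oseen vortex we show
that neither the exponent $3/2$ nor the exponent $5/2$ can be lowered.
\end{abstract}

\section{Introduction}

A columnar vortex is a steady Euler flow $v_0=r\Omega(r)e_\theta$ in
$\mathbb{R}^3$, with vorticity $W=2\Omega+r\Omega'$ along the axis. Kelvin
(\cite{kelvin}) computed the vibrations of a vortex with a uniform core in 1880.
For smooth profiles, the criteria of Rayleigh exclude growing modes that are
planar or axisymmetric, and Howard and Gupta (\cite{howard-gupta}) obtained
partial results for the other modes. Spectral stability under all three
dimensional perturbations was proved much later by Gallay and Smets
(\cite{GS1}), for a class of profiles containing the Lamb-Oseen vortex. In
\cite{GS2} they showed for the same class that the linearized group satisfies
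\begin{equation}
\Vert e^{tL}\Vert_{L^2\to L^2}\le C_\varepsilon e^{\varepsilon|t|}
\quad\text{for every }\varepsilon>0. \label{GS}
\end{equation}
Their arguments use homotopy and contradiction, and give no control of
$C_\varepsilon$. One cannot take $\varepsilon=0$, since short waves are
amplified by a factor of order $t$ through the Orr mechanism. Large transient
growth, including a resonance between the core and the vorticity outside it, was
found numerically by Antkowiak and Brancher (\cite{AB}) and by Pradeep and
Hussain (\cite{PH}); see also \cite{FSJ} and \cite{RS}. Much more is known about
planar perturbations (\cite{BCV}), and an axial flow can make the vortex unstable
(\cite{AO}). To our knowledge (\ref{GS}) has remained the best upper bound in
three dimensions, and it was not known whether the growth is polynomial.

In this paper we prove a polynomial bound and find the optimal exponent. The
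linearized equations are
\begin{equation}
\partial_tU+v_0\cdot\nabla U+U\cdot\nabla v_0+\nabla p=0,\qquad
\nabla\cdot U=0. \label{lin}
\end{equation}
We write them as $\partial_tU=LU$ on the space $X$ of divergence free fields in
$L^2(\mathbb{R}^3)$. Let $\Phi=2\Omega W$ be the Rayleigh function and
$J=\Phi/(\Omega')^2$ the Richardson function. We use the following assumptions.

\medskip
\noindent(H1) $W\in C^1([0,\infty))$, $W\ge0$, $W'\le0$, and $W'(r)<0$ for small
$r>0$. Moreover $rW'$ is bounded and $\int_0^\infty W\,rdr<\infty$.

\noindent(H2) $J$ is nonincreasing on $(0,\infty)$.

\noindent(H3) $|W'|\le C|\Omega'|$ for some constant $C$.
\medskip

\noindent The profiles of \cite{GS1,GS2} satisfy (H1)-(H2). Given (H1),
condition (H3) holds if $r^3W'$ is bounded and $W\in C^2$ with $W'(0)=0$,
$W''(0)<0$. Throughout, the constants in $\lesssim$, $\gtrsim$ and $\approx$
depend only on $W$.

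\begin{thm}\label{thm-upper}
Assume (H1)-(H2).

(i) For all $t\in\mathbb{R}$, $\Vert e^{tL}\Vert\lesssim(1+|t|)^{7/2}$.

\noindent If (H3) also holds, then we have the following.

(ii) For $0<|\RE s|\le1$, $\Vert(s-L)^{-1}\Vert\lesssim|\RE s|^{-5/2}$.

(iii) For $T\ge1$ and $f\in X$,
\[
\Big(\frac1T\int_{-T}^T\Vert e^{tL}f\Vert^2dt\Big)^{1/2}\lesssim T^{3/2}\Vert f\Vert .
\]

(iv) For all $t\in\mathbb{R}$,
\[
\Vert e^{tL}\Vert\lesssim\big((1+|t|)\log(2+|t|)\big)^{3/2}.
\]
\end{thm}

The Kaufmann-Scully vortex $\Omega=(1+r^2)^{-1}$ has $J=1+r^{-2}$. The
Lamb-Oseen vortex $W=e^{-r^2}$ has $1/J=\frac ax\cdot\frac a{1+a}$, where
$x=r^2$ and $a=(e^x-1-x)/x$, and both factors increase. Thus both vortices
satisfy (H1)-(H3). Our second result shows that the exponents in (ii)-(iv) are
optimal.

\begin{thm}\label{thm-lower}
For the Lamb-Oseen vortex there is $C>0$ such that, for all small $\sigma>0$ and
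all large $T$,
\begin{align*}
\sup_{\RE s=\sigma}\Vert(s-L)^{-1}\Vert&\ge\sigma^{-5/2}e^{-C\sqrt{\log(1/\sigma)}},\\
\max_{0\le t\le T}\Vert e^{tL}\Vert&\ge T^{3/2}e^{-C\sqrt{\log T}}.
\end{align*}
In particular,
$\log\max_{0\le t\le T}\Vert e^{tL}\Vert/\log T\to\frac32$ as $T\to\infty$.
\end{thm}

The exponent $3/2$ exceeds the exponent $1$ of the Orr mechanism, and it has a
simple interpretation. The Lamb-Oseen vortex carries bending waves whose critical
layers lie far outside the core, so that they are hardly damped. Initial data of
unit energy near such a layer can be split into $t$ orthogonal packets of size
$t^{-1/2}$ that unmix one after another. Each is amplified by a factor of order
$t$, and all of them drive the bending wave in phase. We do not determine the
factor $T^{o(1)}$ between the two theorems. For profiles with slowly decaying
vorticity the exponent may be smaller than $3/2$.

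The problem is related to the analysis of stratified Couette flow by Yang and Lin
(\cite{YL}), which builds on Hartman (\cite{hartman}). In sheared coordinates
they reduce each Fourier mode to a hypergeometric equation, whose solutions behave
like $t^{-3/2\pm\nu}$ with $\nu=\sqrt{1/4-B^2}$ and $B^2$ the Richardson number.
(See \cite{BCD} and \cite{EN} for more general stratified flows.) The same
equation governs short waves on a vortex, but now $B^2$ depends on the radius and
on the wave numbers, and it can take any nonnegative value. We factor the slower
of the two power laws, with exponent $\alpha=\frac12-\nu$, out of the resolvent
equation. A substitution of this type goes back to Howard (\cite{howard}), and
the values $\alpha=0,\frac12,1$ are used for vortices in
\cite{howard-gupta,GS1}. In \cite{GS1} the exponents $\frac12\pm\nu$ and (H2)
also serve to exclude neutral modes. The new point here is to evaluate $\nu$ at a
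radius that depends on the spectral parameter. With the right radius, all terms of
the resulting energy identity have one sign. This gives a direct proof of spectral
stability, with bounds that are uniform in the wave numbers. To pass from (iii) to
(iv) we use the fact that $\alpha$ is a monotone function of the frequency.

Section 2 reduces the resolvent equation to a scalar problem. Section 3 contains
the coercivity estimates. Theorem \ref{thm-upper} is proved in Section 4 and
Theorem \ref{thm-lower} in Section 5.

\section{Preliminary}

\subsection{Linearized Euler Equation}

From $r\Omega'=W-2\Omega$ we get $\Omega'=r^{-3}\int_0^r\varrho^2W'(\varrho)d\varrho$.
By (H1), $\Omega'$ is negative and bounded, and $W\le2\Omega\le W(0)$. In
particular
\begin{equation}
W^2\le\Phi,\qquad \Omega^2\lesssim r^{-4}\lesssim|\Omega'|\quad\text{for }r\ge r_1,
\label{profile}
\end{equation}
where $r_1>0$ is a fixed radius with $W(r_1)>0$. After rescaling time we may
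assume
\begin{equation}
r|W'|+2W+\Phi\le\tfrac12. \label{normal}
\end{equation}

We use coordinates $(r,\theta,x_3)$. The energy identity
\[
\frac d{dt}\Vert U\Vert^2=-2\RE\int r\Omega'u_r\bar u_\theta
\]
gives $\Vert e^{tL}\Vert\le e^{|t|/2}$. The isometry
$U\mapsto(-u_r,u_\theta,-u_3)(r,-\theta,x_3)$ conjugates $L$ to $-L$, so we only
consider $t\ge0$ and $\RE s>0$.

On fields $U(r)e^{im\theta+ikx_3}$, with $m\in\mathbb{Z}$ and $k\in\mathbb{R}$,
the operator $L$ acts as the bounded operator
\[
L_{m,k}U=-\mathbb{P}\,(im\Omega U-2\Omega u_\theta e_r+Wu_re_\theta).
\]
Here $\mathbb{P}$ is the orthogonal projection of $L^2(rdr)^3$ onto the subspace
$X_{m,k}$ of divergence free fields. It suffices to prove the upper bounds for
$L_{m,k}$, uniformly in $m$ and $k$. By conjugation and reflection in $x_3$ we may
take $m,k\ge0$. From now on $\Vert\cdot\Vert$ is the norm of $L^2(rdr)$, and an
integral without a differential is taken with respect to $rdr$. Except in
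Section 4.1 we assume $m\ge1$.

\subsection{The Radial Equation}

Let
\[
\kappa=\sqrt{m^2/r^2+k^2},\qquad q=\frac m{r\kappa},\qquad n=\frac k\kappa,\qquad
\mu=-\frac{m\Omega'}\kappa=q(2\Omega-W).
\]
Then $0<\mu\le\frac14$, and $n$ is nondecreasing in $r$. The local Richardson
number is
\[
B^2(r)=\frac{n^2\Phi}{\mu^2}=\frac{k^2}{m^2}J(r).
\]
We use the orthonormal frame $e_r$, $e_\parallel=qe_\theta+ne_3$,
$e_\perp=ne_\theta-qe_3$. With $Du=\kappa^{-1}(u'+u/r)$, the divergence
condition reads $u_\parallel=iDu_r$. Let $H$ be the space of functions with
$\Vert u\Vert^2+\Vert Du\Vert^2<\infty$.

Define a variable $y\in\mathbb{R}$ by $dy=\kappa\,dr$, so that
$\partial_y=\kappa^{-1}\partial_r$. For $w=(r/\kappa)^{1/2}u$ we have
\begin{equation}
|u|^2rdr=|w|^2dy,\qquad (r/\kappa)^{1/2}Du=w_y+\frac{n^2}{2r\kappa}w,\qquad
r\kappa\ge1. \label{yvar}
\end{equation}
Thus $H$ is identified with $H^1(\mathbb{R})$, and compactly supported functions
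are dense in it. If $a$ and $a_y$ are bounded, then
\begin{equation}
\int a\,(uD\psi+\psi Du)=-\int r\Big(\frac a{r\kappa}\Big)'u\psi,\qquad u,\psi\in H.
\label{ibp}
\end{equation}

For $s=\sigma+i\tau$ with $\sigma>0$, put
\[
\beta=\tau+m\Omega,\qquad z=\beta-i\sigma .
\]
Then $s+im\Omega=iz$ and $z_y=\beta_y=-\mu$. For $0\le\alpha\le\frac12$ let
\[
b_\alpha=-mr\Big(\frac{(1-\alpha)W+2\alpha\Omega}{m^2+k^2r^2}\Big)'.
\]
By (H1), $b_\alpha$ is nonnegative and bounded. By (\ref{normal}),
$b_0+n^2\Phi\le\frac12$. On $H$ we define a symmetric bilinear form, a linear
map, and, for $f\in X_{m,k}$, a functional:
\begin{align*}
\cB(u,\psi)&=\int Du\,D\psi+u\psi-\Big(\frac{b_0}z+\frac{n^2\Phi}{z^2}\Big)u\psi,\\
Su&=u\,e_r+iDu\,e_\parallel-\frac{nWu}{iz}\,e_\perp,\\
F(\psi)&=-\int\frac1z\Big[if_r\psi+f_\parallel\Big(D\psi+\frac{\mu\psi}z\Big)
+f_\perp\frac{2n\Omega\psi}z\Big].
\end{align*}
Note that
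\begin{equation}
|F(\psi)|\lesssim\Vert f/z\Vert\,N(\psi),\qquad
N(\psi):=\Vert\psi\Vert+\Vert D\psi\Vert+\Vert(\mu+n\Omega)\psi/z\Vert .
\label{source}
\end{equation}

\begin{lem}\label{lem-reduction}
A field $U\in X_{m,k}$ solves $(s-L_{m,k})U=f$ if and only if
\begin{equation}
U=Su+\frac{f_\perp}{iz}e_\perp,\qquad\cB(u,\psi)=F(\psi)\quad\text{for all }\psi\in H,
\label{reduced}
\end{equation}
where $u=u_r$.
\end{lem}

\begin{proof}
The equation says that $izU-2\Omega u_\theta e_r+Wue_\theta-f$ is orthogonal to
$X_{m,k}$. Testing with multiples of $e_\perp$ gives $izu_\perp+nWu=f_\perp$,
which is the first formula. The remaining test fields are the conjugates of
$ve_r-iDv\,e_\parallel$ with $v\in H$. Since $u_\theta=iqDu+nu_\perp$, they give
\begin{multline*}
\int z(uv+Du\,Dv)-2q\Omega vDu-qWuDv-\frac{n^2\Phi}zuv\\
=-\int if_rv+f_\parallel Dv+\frac{2n\Omega}zf_\perp v .
\end{multline*}
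Put $v=\psi/z$, so that $Dv=D\psi/z+\mu\psi/z^2$. The right side becomes
$F(\psi)$. Since $\mu-2q\Omega=-qW$, the left side becomes
\[
\int Du\,D\psi+u\psi-\frac{n^2\Phi}{z^2}u\psi
-\frac{qW}z(uD\psi+\psi Du)-\frac{qW\mu}{z^2}u\psi .
\]
By (\ref{ibp}) the last two terms sum to $-\int b_0u\psi/z$.
\end{proof}

\subsection{Hypergeometric Exponents}

This paragraph interprets the substitution below and is not used in the proofs.
Freeze the coefficients of (\ref{lin}) at one radius and follow a short wave in
coordinates sheared by the flow. If $\kappa\xi(t)$ is its radial wave number, then
$\dot\xi=\mu$ and
\[
\frac d{dt}\big((1+\xi^2)u_r\big)=2n\Omega u_\perp,\qquad
\frac d{dt}u_\perp=-nWu_r .
\]
Eliminating $u_\perp$, we obtain
\[
(1+\xi^2)\partial_\xi^2u_r+4\xi\,\partial_\xi u_r+(2+B^2)u_r=0 .
\]
This is the equation solved in \cite{YL}. For $0<B^2<\frac14$ its solutions are
hypergeometric functions that behave like $\xi^{-3/2\pm\nu}$. Under the Laplace
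transform, the slower decay $t^{-3/2+\nu}$ corresponds to a singularity
$z^\alpha$, where $\alpha=\frac12-\nu$ is the smaller root of
$\alpha(1-\alpha)=B^2$.

\begin{lem}\label{lem-factor}
For $\alpha\in[0,\frac12]$ and $\chi,\eta\in H$,
\[
\cB(z^\alpha\chi,z^\alpha\eta)=\int z^{2\alpha}\Big[D\chi\,D\eta+\chi\eta
-\Big(\frac{b_\alpha}z+\frac{(B^2-\alpha(1-\alpha))\mu^2}{z^2}\Big)\chi\eta\Big].
\]
\end{lem}

\begin{proof}
We have $D(z^\alpha\chi)=z^\alpha(D\chi-\alpha\mu\chi/z)$. By (\ref{ibp}),
\[
-\alpha\int\mu z^{2\alpha-1}(\chi D\eta+\eta D\chi)
=\int z^{2\alpha}\Big[\frac{\alpha r}z\Big(\frac\mu{r\kappa}\Big)'
+\frac{\alpha(1-2\alpha)\mu^2}{z^2}\Big]\chi\eta .
\]
It remains to note that $\alpha^2+\alpha(1-2\alpha)=\alpha(1-\alpha)$ and
$b_0-\alpha r(\mu/(r\kappa))'=b_\alpha$.
\end{proof}

\section{Coercivity by the hypergeometric exponent}

In this section $0<\sigma\le1$. We write $z=|z|e^{-i\gamma}$ with
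$\gamma\in(0,\pi)$. Then
\[
\sin\gamma=\frac\sigma{|z|},\qquad\gamma_y=\frac{\sigma\mu}{|z|^2}>0 .
\]

\subsection{The choice of the exponent}

The factor $z^\alpha$ gives no coercivity when $\alpha$ is small, so we add a
small phase. Let $\rho=4\sup\mu\le1$, $\beta_+=\max(\beta,0)$, and
\[
\varphi=\frac\sigma{2(\sigma+\beta_++\rho)},\qquad h=\frac\sigma{|z|+\rho}.
\]
Directly from the definitions,
\begin{equation}
\frac h4\le\varphi\le\frac{\min(\gamma,1)}2,\qquad|\varphi_y|\le\frac\varphi4,\qquad
0\le\frac{d\varphi}{d\gamma}\le\frac12 . \label{phi}
\end{equation}
For $\gamma\ge\pi/2$ the function $\varphi$ equals the constant
$\varphi_0=\sigma/(2(\sigma+\rho))$. For $\alpha\in[0,\frac12]$ set
\[
\lambda=1-2\alpha,\qquad\Theta=2\alpha\gamma+\lambda\varphi,\qquad
\gamma_\alpha=\frac{\pi+\lambda\varphi_0}{1+\lambda}\in\Big(\frac\pi2,\pi\Big].
\]
The angle $\gamma_\alpha$ is continuous and strictly increasing in $\alpha$, and
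$\gamma_{1/2}=\pi$. By the concavity of the sine,
\begin{equation}
\sin\Theta\ge2\alpha\sin\gamma+\lambda\sin\varphi\gtrsim h,\qquad
\sin(\gamma-\Theta)\ge0 . \label{signs}
\end{equation}
The angle $2\gamma-\Theta=(1+\lambda)\gamma-\lambda\varphi$ lies in
$[\gamma,2\gamma]$. Its derivative in $\gamma$ is at least $1$, and it equals
$\pi$ at $\gamma=\gamma_\alpha$. Hence $\sin(2\gamma-\Theta)$ has the sign of
$\gamma_\alpha-\gamma$, and
\begin{equation}
\sin(2\gamma-\Theta)\gtrsim\min(\gamma,\gamma_\alpha-\gamma)\quad\text{when }
\gamma<\gamma_\alpha . \label{gap}
\end{equation}

\begin{lem}\label{lem-alpha}
There is $\alpha=\alpha(s)\in[0,\frac12]$, nonincreasing in $\tau$, such that
$B^2\ge\alpha(1-\alpha)$ where $\gamma<\gamma_\alpha$, and
$B^2\le\alpha(1-\alpha)$ where $\gamma\ge\gamma_\alpha$.
\end{lem}

\begin{proof}
Consider the set of $a\in[0,\frac12]$ such that $B^2\ge a(1-a)$ wherever
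$\gamma<\gamma_a$. It is a closed interval containing $0$. Let $\alpha$ be its
maximum. When $\tau$ increases, $\gamma$ decreases at every $r$ while $\gamma_a$
is unchanged. So $\alpha$ is nonincreasing in $\tau$.

Suppose $\gamma(r)>\gamma_\alpha$. Then $\alpha<\frac12$. For $a$ slightly larger
than $\alpha$ there is $\tilde r$ with $\gamma(\tilde r)<\gamma_a<\gamma(r)$ and
$B^2(\tilde r)<a(1-a)$. Then $\tilde r<r$, so $B^2(r)<a(1-a)$ by (H2). Now let
$a\downarrow\alpha$. The case $\gamma(r)=\gamma_\alpha$ follows by continuity.
\end{proof}

From now on $\alpha$ is this exponent. Therefore
\[
Q:=\big(B^2-\alpha(1-\alpha)\big)\,\frac{\mu^2}{|z|^2}\,\sin(2\gamma-\Theta)\ge0 .
\]
Let $D_\alpha u=z^\alpha D(z^{-\alpha}u)=Du+\alpha\mu u/z$, and define
\[
\cE(u)=\int(\sigma+\sin\Theta)\big(|D_\alpha u|^2+|u|^2\big)+Q|u|^2 .
\]

\subsection{The basic inequality}

Let $\zeta$ be the piecewise linear function of $|\beta|$ that equals $0$ for
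$|\beta|\le1$ and $1$ for $|\beta|\ge2$.

\begin{lem}\label{lem-coercive}
Assume (H1)-(H2). For all $u\in H$,
\begin{equation}
\cE(u)\lesssim-\IM\cB(u,e^{-i\Theta}\bar u)+\sigma|\cB(u,\zeta^2\bar u)| .
\label{coercive}
\end{equation}
Moreover, $\cB$ defines an isomorphism from $H$ to its dual for every $s$ with
$\RE s>0$. The inverse is analytic in $s$ and is bounded on each half plane
$\RE s\ge\sigma_0>0$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem-factor} with $\chi=z^{-\alpha}u$ and
$\eta=e^{-i\lambda\varphi}\bar\chi$. Then $z^\alpha\eta=e^{-i\Theta}\bar u$, and
\begin{align*}
-\IM\cB(u,e^{-i\Theta}\bar u)=\int&\sin\Theta\,\big(|D_\alpha u|^2+|u|^2\big)
+\frac{b_\alpha\sin(\gamma-\Theta)}{|z|}|u|^2\\
&+Q|u|^2+\lambda\varphi_y\RE\big(e^{-i\Theta}\bar uD_\alpha u\big).
\end{align*}
The second term is nonnegative. By (\ref{phi}) and (\ref{signs}) we have
$\lambda|\varphi_y|\le\frac12\sin\Theta$, so the last term is at most a quarter
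of the first in absolute value. Hence
\[
\int\sin\Theta\,\big(|D_\alpha u|^2+|u|^2\big)+Q|u|^2
\le-\tfrac43\IM\cB(u,e^{-i\Theta}\bar u).
\]
Where $|\beta|\le2$ we have $\sin\Theta\gtrsim h\gtrsim\sigma$. Where
$|\beta|\ge1$ we have $|b_0/z+n^2\Phi/z^2|\le\frac12$ and
$|D_\alpha u|\le|Du|+|u|$. Since $|\zeta_y|\le1$,
\[
\RE\cB(u,\zeta^2\bar u)\ge\frac12\int\zeta^2\big(|Du|^2+|u|^2\big)
-2\int_{|\beta|\le2}|u|^2 .
\]
These estimates give (\ref{coercive}).

We have $\cE(u)\gtrsim\sigma^3\Vert u\Vert_H^2$, and both test functions in
(\ref{coercive}) have $H$ norm $\lesssim\sigma^{-1}\Vert u\Vert_H$. So the
operator defined by $\cB$ is bounded below by a multiple of $\sigma^4$ for
$0<\sigma\le1$. For $\RE s\ge1$ we have
$\RE\cB(u,\bar u)\ge\frac12\Vert u\Vert_H^2$, so the operator is invertible
there. It is analytic in $s$, and the method of continuity completes the proof.
\end{proof}

Since $|\Theta_y|\lesssim1+\mu/|z|$, both test functions $\psi$ in
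(\ref{coercive}) satisfy $N(\psi)\lesssim N(u)$. By (\ref{source}), the solution
of (\ref{reduced}) obeys
\begin{equation}
\cE(u)\lesssim\Vert f/z\Vert\,N(u). \label{apriori}
\end{equation}

\subsection{Estimates near the critical layer}

Let $\ell=1+\log(1/\sigma)$.

\begin{lem}\label{lem-weights}
Assume (H1)-(H3). There is $\Lambda\in\{1,\ell\}$, depending on $m,k,s$, such that
for all $u\in H$,
\begin{align}
\Vert Su\Vert^2+\alpha\Vert\mu u/z\Vert^2&\lesssim\Lambda\,\sigma^{-1}\cE(u),
\label{w1}\\
N(u)^2&\lesssim\Lambda^{-1}\sigma^{-2}\cE(u). \label{w2}
\end{align}
\end{lem}

\begin{proof}
We use $r\Omega''=W'-3\Omega'$, $|\kappa'|\le\kappa/r$ and $r\kappa\ge1$.
Together with (H3), these give
\begin{equation}
|W_y|+|\mu_y|\lesssim\mu=|\beta_y| . \label{lip}
\end{equation}
Thus $W$ and $\mu$ are Lipschitz functions of $\beta$, and $\mu$ varies by a
bounded factor on unit intervals in $y$. If $\beta$ has a zero, we place it at
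$y=0$ and write $\mu_c=\mu|_{y=0}$. We set $\Lambda=\ell$ if this zero exists,
$\alpha>\frac14$ and $\mu_c>1/\ell$. Otherwise we set $\Lambda=1$.

Write $\cE=\cE(u)$ and $w=(r/\kappa)^{1/2}u=z^\alpha\chi$. By (\ref{yvar}),
\begin{equation}
\int_{\mathbb{R}}\sin\Theta\,|z|^{2\alpha}\big(|\chi_y|^2+|\chi|^2\big)dy\lesssim\cE .
\label{chi}
\end{equation}

\emph{Step 1. We show that
$\alpha\sigma\Vert\mu u/z\Vert^2\lesssim\Lambda\cE$.}
If $\beta$ has no zero in $[y-1,y+1]$, then $|\beta(y)|\gtrsim\mu(y)$, and these
points contribute $\lesssim\sigma\Vert u\Vert^2\le\cE$. It remains to treat the
interval $|y|\le1$ around a zero. There $\mu\approx\mu_c$ and
\[
|z|\approx\mu_cd,\qquad\sin\gamma\approx\varepsilon/d,\qquad\text{where }
\varepsilon=\sigma/\mu_c,\quad d=|y|+\varepsilon .
\]
If $\varepsilon\ge1$, then $\mu/|z|\lesssim1$ and we are done. Let
$\varepsilon<1$.

We always have $\sin\Theta\ge2\alpha\sin\gamma$. For $y>0$ we have
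$\gamma>\pi/2$, hence $\Theta\ge\alpha\pi$ and
$\pi-\Theta\ge2\alpha\sin\gamma+2\lambda$. So
$\sin\Theta\gtrsim\alpha(\sin\gamma+\lambda)$ for $y>0$. With
$\tilde\chi=\mu_c^\alpha\chi$, estimate (\ref{chi}) gives $\alpha I\lesssim\cE$,
where
\[
I=\int_{-1}^1\omega\,\big(|\tilde\chi_y|^2+|\tilde\chi|^2\big)dy,\qquad
\omega=\Big(\frac\varepsilon d+\lambda\mathbf 1_{y>0}\Big)d^{1-\lambda}.
\]
Let $M=\min(\varepsilon^{-1},\lambda^{-2})$. At some point of $[\frac12,1]$ we
have $|\tilde\chi|^2\lesssim I/(\varepsilon+\lambda)\le MI$. Also
\[
\int_0^1\frac{dy}\omega\lesssim M,\qquad
\int_{y}^0\frac{d\tilde y}\omega\le\frac{d(y)^{1+\lambda}}\varepsilon\quad(y<0).
\]
By Cauchy-Schwarz, $|\tilde\chi|^2\lesssim(M+d^{1+\lambda}/\varepsilon)I$ on
$[-1,1]$. Therefore
\[
\sigma\int_{-1}^1\frac{\mu^2|w|^2}{|z|^2}dy
\approx\mu_c\varepsilon\int_{-1}^1\frac{|\tilde\chi|^2}{d^{1+\lambda}}dy
\lesssim\mu_c\Big(1+M\varepsilon\int_{-1}^1\frac{dy}{d^{1+\lambda}}\Big)I .
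\]
If $\lambda\ge\frac12$, the bracket is bounded. If $\lambda<\frac12$, it is
$\lesssim1+M\varepsilon^{1-\lambda}\ell$, because $\varepsilon\ge\sigma$. In this
case $M\varepsilon^{1-\lambda}\lesssim1$. To see this, use $M\le\varepsilon^{-1}$
when $\lambda\log(1/\varepsilon)\le1$, and $M\le\log^2(1/\varepsilon)$ otherwise.
The claim follows from the definition of $\Lambda$.

\emph{Step 2. We prove the pointwise bound}
\begin{equation}
\frac{\sigma n^2W^2}{|z|^2}\lesssim Q+\frac{\alpha\sigma\mu^2}{|z|^2}+\sigma .
\label{point}
\end{equation}
This is clear if $|z|\ge1$, so let $|z|\le1$. Recall that $n^2W^2\le B^2\mu^2$.
If $\gamma\ge\gamma_\alpha$, then $B^2\le\alpha$ by Lemma \ref{lem-alpha}. If
$\gamma_\alpha-\gamma>\frac12\sin\gamma$, then
$\sin(2\gamma-\Theta)\gtrsim\sin\gamma\ge\sigma$ by (\ref{gap}). In both cases
(\ref{point}) follows.

In the remaining case $0<\gamma_\alpha-\gamma\le\frac12\sin\gamma$. Then
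$\sin\gamma_\alpha\ge\frac12\sin\gamma$, and
$\beta_\alpha=\sigma\cot\gamma_\alpha$ satisfies
\[
0<\beta-\beta_\alpha=\frac{\sigma\sin(\gamma_\alpha-\gamma)}{\sin\gamma\,\sin\gamma_\alpha}\le|z| .
\]
If $\beta$ never takes the value $\beta_\alpha$, then $\tau\ge\beta_\alpha$, and
so $W\le2m\Omega\le2|z|$. Otherwise $\beta(r_\alpha)=\beta_\alpha$ for some
$r_\alpha>r$, and $B^2(r_\alpha)\le\alpha$. Since $n$ is nondecreasing,
(\ref{lip}) gives
\[
nW(r)\lesssim nW(r_\alpha)+|z|\le\sqrt\alpha\,\mu(r_\alpha)+|z|
\lesssim\sqrt\alpha\,\mu(r)+|z| .
\]
This proves (\ref{point}). Steps 1 and 2 imply (\ref{w1}), because
$|Du|\le|D_\alpha u|+\alpha\mu|u/z|$.

\emph{Step 3. We prove (\ref{w2}).} Every $y$ is an endpoint of a unit interval
on which $|z|\ge|z(y)|$. The weight $h$ varies by a bounded factor on this
interval, since $|z_y|\le\rho$. Sobolev's inequality for $\chi$ on this interval,
together with (\ref{signs}) and (\ref{chi}), gives $\sup h|w|^2\lesssim\cE$.

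Let $g=\mu^2+n^2\Omega^2\mathbf 1_{r\ge r_1}$. We have
$\rho\lesssim\min(1,m/k)$, and by (\ref{profile}),
\[
\frac{n^2\Omega^2}\mu=\frac{nk\,\Omega^2}{m|\Omega'|}\lesssim\frac km\qquad(r\ge r_1).
\]
Hence $\rho g\lesssim\mu$. Where $|z|\ge\rho$ we have
$\sigma^2g/|z|^2\lesssim h$. Where $|z|\le\rho$ we have $\sigma\le2\rho h$, and
so $\sigma^2g/|z|^2=\sigma\gamma_yg/\mu\lesssim h\gamma_y$. Since
$\int\gamma_ydy\le\pi$, we obtain
\[
\sigma^2\int\frac{g|u|^2}{|z|^2}\lesssim\int h|u|^2+\sup h|w|^2\lesssim\cE .
\]
For $r\le r_1$ we have $\Omega\lesssim W$, and we use (\ref{w1}) instead. As
$\sigma\ell\lesssim1$, this proves $N(u)^2\lesssim\sigma^{-2}\cE$, which is
(\ref{w2}) when $\Lambda=1$.

If $\Lambda=\ell$, then $\alpha>\frac14$, and $1/\ell<\mu_c\lesssim\mu+|z|$ by
(\ref{lip}). So (\ref{w1}) gives
\[
\Vert u/z\Vert^2\lesssim\ell^2\big(\Vert\mu u/z\Vert^2+\Vert u\Vert^2\big)
\lesssim\ell^3\sigma^{-1}\cE .
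\]
Thus $N(u)^2\lesssim\ell^3\sigma^{-1}\cE\lesssim\ell^{-1}\sigma^{-2}\cE$.
\end{proof}

\section{Growth estimates for the linearized group}

In this section we prove Theorem \ref{thm-upper}. We write $U(t)=e^{tL_{m,k}}f$.

\subsection{The case $m=0$}

Let $U_p=(u_r,u_3)$ and $\xi=\int_0^tu_rdt$. The pressure does not enter the
equation for $u_\theta$, so $u_\theta=f_\theta-W\xi$. Hence
\[
\frac d{dt}\big(\Vert U_p\Vert^2+\Vert\sqrt\Phi\,\xi\Vert^2\big)
=4\RE\int\Omega f_\theta\bar u_r\lesssim\Vert f\Vert\,\Vert U_p\Vert .
\]
Since $W^2\le\Phi$, we get $\Vert U(t)\Vert\lesssim(1+t)\Vert f\Vert$. This
implies (i)-(iv) for $m=0$.

\subsection{The case $m\ge1$: resolvent and mean square bounds}

By Lemmas \ref{lem-reduction} and \ref{lem-coercive}, $L_{m,k}$ has no spectrum
in $\RE s>0$. It is a bounded operator, so $U(t)$ grows subexponentially, and its
Laplace transform is $\hat U(s)=(s-L_{m,k})^{-1}f$. Let $0<\sigma\le1$. For every
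$r$ we have $\int|z|^{-2}d\tau=\pi/\sigma$, and so
\begin{equation}
\int_{\mathbb{R}}\Vert f/z\Vert^2d\tau=\frac\pi\sigma\Vert f\Vert^2 . \label{fz}
\end{equation}

Assume first only (H1)-(H2). From $|z|\ge\sigma$ and the definition of $\cE$ we
have $N(u)+\Vert Su\Vert\lesssim\sigma^{-3/2}\cE(u)^{1/2}$. Then (\ref{apriori})
and (\ref{reduced}) give $\Vert\hat U(s)\Vert\lesssim\sigma^{-3}\Vert f/z\Vert$.
By Plancherel's theorem and (\ref{fz}),
\[
\int_0^\infty e^{-2\sigma t}\Vert U(t)\Vert^2dt\lesssim\sigma^{-7}\Vert f\Vert^2 .
\]
For $T\ge1$ the energy identity gives
\begin{equation}
\Vert U(T)\Vert^2\lesssim\int_{T-1}^T\Vert U(t)\Vert^2dt . \label{local}
\end{equation}
Taking $\sigma=1/T$ proves (i).

Now assume (H3) as well. By (\ref{apriori}) and (\ref{w2}),
$\cE(u)\lesssim\Lambda^{-1}\sigma^{-2}\Vert f/z\Vert^2$. By (\ref{w1}),
\[
\Vert\hat U(s)\Vert\lesssim\sigma^{-3/2}\Vert f/z\Vert\le\sigma^{-5/2}\Vert f\Vert ,
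\]
which is (ii). Plancherel's theorem and (\ref{fz}) now give
\[
\int_0^\infty e^{-2\sigma t}\Vert U(t)\Vert^2dt\lesssim\sigma^{-4}\Vert f\Vert^2 ,
\]
and the choice $\sigma=1/T$ gives (iii).

\subsection{The case $m\ge1$: pointwise bound}

Estimates (iii) and (\ref{local}) only give growth of order $T^2$. We gain half a
power by duality. Let $g\in L^2((0,1);L^2(rdr)^3)$ have norm one, and let
$\hat g(s)$ be its Laplace transform. For $0<\sigma\le1$,
\begin{equation}
\int_{\mathbb{R}}\big(\Vert\hat g\Vert^2+\sigma\Vert\hat g/z\Vert^2\big)d\tau\lesssim1 .
\label{g}
\end{equation}
For the second term we used $|\hat g(s,r)|\le\Vert g(\cdot,r)\Vert_{L^2(0,1)}$.
Define $v=v(s)\in H$ by
\[
\cB(v,\psi)=\int\hat g\cdot S\psi\quad\text{for all }\psi\in H,
\]
where the dot product is bilinear.

\begin{lem}\label{lem-dual}
For $0<\sigma\le1$,
$Y(\sigma):=\int_{\mathbb{R}}\cE(v(\sigma+i\tau))\,d\tau\lesssim\ell^3$.
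\end{lem}

\begin{proof}
By Lemma \ref{lem-coercive}, $Sv$ is analytic in $\RE s>0$, and
$\Vert Sv\Vert\le C(\sigma)\Vert\hat g(s)\Vert$ for $\RE s\ge\sigma$. In
particular $Y(\sigma)$ is finite. By the Paley-Wiener theorem, $Sv$ is the Laplace
transform of a function $V(t)$ on $t\ge0$, and
\[
Z(\sigma):=\sigma\int_0^\infty e^{-2\sigma t}\Vert V(t)\Vert^2dt
\]
is finite for every $\sigma>0$. By (\ref{w1}), $Z(\sigma)\lesssim\ell\,Y(\sigma)$.
Let $Z_*(\sigma)=\sup_{[\sigma,1]}Z$, which is also finite.

We apply (\ref{coercive}) to $v$. In the frame $(e_r,e_\parallel,e_\perp)$,
\[
S(e^{-i\Theta}\bar v)=A\,\overline{Sv}+\Theta_ye^{-i\Theta}\bar v\,e_\parallel,\qquad
A=e^{-i\Theta}\operatorname{diag}(1,-1,-e^{2i\gamma}).
\]
Since $|\Theta_y|\le2\alpha\sigma\mu/|z|^2+\sin\Theta$, estimate (\ref{w1}) gives
\[
\int|\hat g|\,|\Theta_y|\,|v|+\sigma\Big|\int\hat g\cdot S(\zeta^2\bar v)\Big|
\lesssim\big(\Vert\hat g\Vert+\sigma^{1/2}\Vert\hat g/z\Vert\big)\big(\ell\,\cE(v)\big)^{1/2}.
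\]
We integrate (\ref{coercive}) in $\tau$ and use (\ref{g}). This yields
\begin{equation}
Y(\sigma)\lesssim\ell+\Big|\int_{\mathbb{R}}\int(A\hat g)\cdot\overline{Sv}\;d\tau\Big| .
\label{Y}
\end{equation}

For fixed $r$ and $\sigma$, each of $\alpha$, $\gamma$ and $\varphi$ is a bounded
monotone function of $\tau$. Thus $A$ has uniformly bounded variation in $\tau$,
and its inverse Fourier transform is $O(1/|t|)$ away from $t=0$. Let $\tilde g$ be
the inverse Fourier transform of $\tau\mapsto A\hat g(\sigma+i\tau)$. Its $L^2$
norm in $(t,r)$ is at most one. Because $g$ is supported in $[0,1]$, we also have
$\Vert\tilde g(t)\Vert\lesssim1/t$ for $t\ge2$. By Plancherel's theorem, the last
term in (\ref{Y}) is at most a constant times
\[
\Big(\int_0^2\Vert V\Vert^2dt\Big)^{1/2}
+\int_2^\infty e^{-\sigma t}\Vert V(t)\Vert\frac{dt}t .
\]
The first term is $\lesssim Z(1)^{1/2}$. In the second we use Cauchy-Schwarz. An
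interval $[2^j,2^{j+1}]$ with $2^j\le1/\sigma$ contributes
$\lesssim Z(2^{-j})^{1/2}$, and the range $t\ge1/\sigma$ contributes
$\lesssim Z(\sigma)^{1/2}$. Hence
\[
Y(\sigma)\lesssim\ell\,\big(1+Z_*(\sigma)^{1/2}\big).
\]
Applying this at every point of $[\sigma,1]$, we find
$Z_*\lesssim\ell^2(1+Z_*^{1/2})$. So $Z_*\lesssim\ell^4$, and therefore
$Y\lesssim\ell^3$.
\end{proof}

Let $T\ge1$ and $\sigma=1/T$. By (\ref{reduced}) and the symmetry of $\cB$,
\[
\int\hat g\cdot\hat U=\cB(v,u)+\int\frac{\hat g_\perp f_\perp}{iz}
=F(v)+\int\frac{\hat g_\perp f_\perp}{iz}.
\]
By (\ref{source}) and (\ref{w2}), this is at most a constant times
$\Vert f/z\Vert\,(\sigma^{-1}\cE(v)^{1/2}+\Vert\hat g\Vert)$. Laplace inversion,
(\ref{fz}), (\ref{g}) and Lemma \ref{lem-dual} give
\begin{align*}
\Big|\int_0^1\int g(t)\cdot U(T-t)\;dt\Big|
&\le\frac{e^{\sigma T}}{2\pi}\int_{\mathbb{R}}\Big|\int\hat g\cdot\hat U\Big|\,d\tau\\
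&\lesssim\sigma^{-1/2}\Vert f\Vert\,\big(\sigma^{-1}Y(\sigma)^{1/2}+1\big)
\lesssim(T\ell)^{3/2}\Vert f\Vert .
\end{align*}
Taking the supremum over $g$ and using (\ref{local}), we obtain (iv). This
completes the proof of Theorem \ref{thm-upper}.

\section{Sharpness for the Lamb-Oseen vortex}

In this section $W$ is a positive multiple of $e^{-r^2}$ and $m=1$. For small
$\sigma$ we set
\[
R=\sqrt{3\log(1/\sigma)},\qquad\tau=-\Omega(2R).
\]
Then $\beta$ vanishes at $r=2R$. Since $\Omega$ is asymptotic to a multiple of
$r^{-2}$, we have $\Omega/2\le\beta\le\Omega$ for $r\le R$.

\subsection{A bending wave with a distant critical layer}

Consider the truncated real potential and its quadratic form on $H$,
\[
\cV=\Big(\frac{b_0}\beta+\frac{n^2\Phi}{\beta^2}\Big)\mathbf 1_{r\le R},\qquad
a_k(v)=\int|Dv|^2+(1-\cV)|v|^2 .
\]
For $k$ in a compact subset of $(0,\infty)$ we have
$b_0+n^2\Phi\lesssim\min(1,r^2)W$. Hence, uniformly in $R$,
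\begin{equation}
0\le\cV\lesssim\min(1,r^2)\,(1+r^4)\,e^{-r^2}. \label{V}
\end{equation}

\begin{lem}\label{lem-mode}
There are constants $k_0,C>1$ with the following property. For every large $R$
there are $k\in[1,k_0]$ and a real $v\in H$ with $\Vert v\Vert=1$ such that
\begin{equation}
\int Dv\,D\psi+(1-\cV)v\psi=0\quad\text{for all }\psi\in H, \label{mode}
\end{equation}
and $|v(r)|\ge e^{-CR}$ for $|r-2R|\le1$.
\end{lem}

\begin{proof}
The right side of (\ref{V}) tends to zero as $y\to\pm\infty$. By (\ref{yvar}),
such a potential is a relatively compact perturbation of the form
$\Vert Dv\Vert^2+\Vert v\Vert^2$. So the essential spectrum of $a_k$ lies in
$[1,\infty)$. By comparison with the right side of (\ref{V}), the form $a_1$ has
at most $j$ negative eigenvalues, with $j$ independent of $R$.

On $[\frac12,1]$ we have
\[
\cV\ge\frac{2n^2W}\Omega=\frac{4n^2r^2}{e^{r^2}-1}\ge\frac{4n^2}{e-1}\ge2n^2 .
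\]
Fix a subspace of $C_c^\infty(\frac12,1)$ of dimension $j+1$. As $k\to\infty$, we
have $n\to1$ on $[\frac12,1]$, and $\Vert Dv\Vert/\Vert v\Vert\to0$ uniformly on
this subspace. So $a_{k_0}$ is negative definite on it for some $k_0$ independent
of $R$. The $(j+1)$-th min-max value of $a_k$ is continuous in $k$. It is
nonnegative at $k=1$ and negative at $k=k_0$. Therefore it vanishes at some $k$,
and it is then an eigenvalue. This gives (\ref{mode}).

With $\pi_v=\kappa^{-1}Dv$, equation (\ref{mode}) is the system
\[
v'=\kappa^2\pi_v-v/r,\qquad\pi_v'=(1-\cV)v .
\]
For $r>R$ its square integrable solution is $v=cK_1'(kr)$, where $K_1$ is the
modified Bessel function. Hence $|v|\approx|v(2R)|$ for $|r-2R|\le1$, and
\[
|\pi_v(2R)|\lesssim|v(2R)|,\qquad\int_{r>2R}|v|^2\lesssim R\,|v(2R)|^2 .
\]
By (\ref{V}) there is $r_0>0$, independent of $R$, such that $\cV\le\frac12$ on
$(0,r_0]$. On $[r_0,2R]$ the coefficients of the system are uniformly bounded. So
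Gronwall's inequality gives $|v|+|\pi_v|\lesssim e^{CR}|v(2R)|$ there. Finally,
integration by parts on $(0,r_0)$ gives
\[
\int_{r<r_0}|Dv|^2+\tfrac12|v|^2\le r_0|v\pi_v|(r_0).
\]
Altogether $1=\Vert v\Vert\le e^{CR}|v(2R)|$, with a larger $C$.
\end{proof}

\subsection{The lower bounds}

Take $k$ and $v$ from Lemma \ref{lem-mode}, and let $s=\sigma+i\tau$. We claim
that
\begin{equation}
\Big|\frac{b_0}z+\frac{n^2\Phi}{z^2}-\cV\Big|\lesssim\sigma\qquad\text{for all }r>0 .
\label{diff}
\end{equation}
For $r\le R$ the left side is $\lesssim\sigma W/\Omega^3\lesssim\sigma$. For $r>R$
it is $\lesssim\sigma^{-2}e^{-R^2}=\sigma$.

Every field $f=f_\perp e_\perp$ is divergence free. Choose $f_\perp$ of norm one
and proportional to the conjugate of $n\Omega v/z^2$. For $|r-2R|\le\sigma$ we
have $|z|\lesssim\sigma$, $n\gtrsim1$ and $\Omega\gtrsim R^{-2}$. Hence, after
enlarging $C$,
\[
|F(v)|=2\Vert n\Omega v/z^2\Vert\gtrsim\sigma^{-3/2}e^{-CR}.
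\]
Let $u$ solve (\ref{reduced}). By (\ref{mode}) and (\ref{diff}),
\[
|F(v)|=|\cB(u,v)|\lesssim\sigma\Vert u\Vert .
\]
Therefore $\Vert(s-L_{1,k})^{-1}\Vert\gtrsim\sigma^{-5/2}e^{-CR}$. The form $\cB$
and the functional $F$ depend continuously on $k>0$, so the same bound holds for
all nearby $k$. It follows that it holds for $(s-L)^{-1}$ on $X$. This is the
first estimate of Theorem \ref{thm-lower}.

For the second, let $\sigma=(\log T)^2/T$. By Theorem \ref{thm-upper}(iv),
\[
\Vert(s-L)^{-1}\Vert\le\frac1\sigma\max_{0\le t\le T}\Vert e^{tL}\Vert
+C\int_T^\infty t^2e^{-\sigma t}dt ,
\]
and the last integral tends to zero as $T\to\infty$. So the maximum is at least
$T^{3/2}e^{-C\sqrt{\log T}}$, again with a larger $C$. The limit in Theorem
\ref{thm-lower} follows from this and Theorem \ref{thm-upper}(iv).

\begin{remark}
Suppose Theorem \ref{thm-upper}(iii) held with $T^a$ in place of $T^{3/2}$, where
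$a\ge0$. Integrating $e^{-st}e^{tL}f$ over dyadic intervals would give
$\Vert(s-L)^{-1}\Vert\lesssim\sigma^{-1-a}$. So the exponent in (iii) is also
optimal for the Lamb-Oseen vortex.
\end{remark}

\end{document}
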